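\documentclass[12pt,leqno]{article}
\usepackage{amsmath,amssymb,latexsym}

\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Eh}{\mathcal{E}}
\newcommand{\Fh}{\mathcal{F}}
\newcommand{\Ih}{\mathcal{I}}
\newcommand{\Jh}{\mathcal{J}}
\newcommand{\Oh}{\mathcal{O}}
\newcommand{\Vh}{\mathcal{V}}
\newcommand{\Yh}{\mathcal{Y}}
\newcommand{\Zh}{\mathcal{Z}}
\newcommand{\eX}{\mathfrak{X}}
\newcommand{\eo}{\mathfrak{o}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\oK}{\overline{K}}
\newcommand{\oX}{\overline{X}}
\newcommand{\tX}{\widetilde{X}}
\newcommand{\tU}{\widetilde{U}}
\newcommand{\Os}{\Oh^{\sharp}}
\newcommand{\Osp}{\Oh^{\sharp+}}
\newcommand{\Of}{\Oh^{\flat}}
\newcommand{\Ofp}{\Oh^{\flat+}}
\newcommand{\vp}{\varpi}
\newcommand{\ve}{\varepsilon}
\newcommand{\Gal}{\mathrm{Gal}}
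\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\Rep}{\mathbf{Rep}}
\newcommand{\Bun}{\mathbf{Vec}}
\newcommand{\MIC}{\mathbf{MIC}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newenvironment{proof}{\noindent{\bf Proof}}{\mbox{}\hfill$\Box$\medskip}
\newenvironment{proofof}{\noindent{\bf Proof of}}{\mbox{}\hfill$\Box$\medskip}

\begin{document}
\title{Vector bundles and $p$-adic representations\\ away from the Hodge--Tate point}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

Flat vector bundles on a compact Riemann surface are the same thing as complex representations of its fundamental group. No stability condition enters. Accordingly Weil's theorem \cite{W} obtains from a representation every holomorphic bundle whose indecomposable summands have degree zero, including many unstable ones. Stability appears when flat bundles are replaced by Higgs bundles. On the twistor line, Higgs bundles live over one point and flat bundles over all the others.

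The $p$-adic theory begun by Deninger and Werner \cite{DW1}, \cite{DW2} and by Faltings \cite{Fa2} concerns the point which carries the Higgs bundles. In this paper we treat all the other points, and we show that there every bundle on a curve comes from a representation.

Let $X$ be a smooth projective geometrically connected curve over a finite extension $K$ of $\Q_p$, with arbitrary reduction, and put $\oX=X\otimes_K\oK$. Let $\Omega$ be an untilt of $\C_p^{\flat}$, where $\Omega=\C_p^{\flat}$ is allowed. A perfectoid space over $X_{\C_p}$ can be tilted and then untilted over $\Omega$. This defines a sheaf of $\Omega$-algebras $\Os$ on the $v$-site of $X_{\C_p}$. Up to Frobenius, the untilts of characteristic zero are the closed points of the Fargues--Fontaine curve \cite{FF}, the $p$-adic twistor line. The field $\C_p$ itself is the Hodge--Tate point $\infty$. Our main result, theorem \ref{main}, says that {\it for every untilt other than $\infty$ the functor}
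\[
\left\{\begin{array}{c}\mbox{continuous representations of }\pi_1(\oX)\\ \mbox{on finite dimensional $\Omega$-vector spaces}\end{array}\right\}\longrightarrow\{\mbox{vector bundles over }\Os\}
\]
{\it is an equivalence of categories.} There is no assumption of stability or smallness, no Frobenius structure, and no restriction on $p$ or on the rank.

For $\Omega=\C_p^{\flat}$ the sheaf $\Os=\Of$ is the structure sheaf of the diamond of $X_{\C_p}$, and we obtain
\[
H^1_v(X_{\C_p},\GL_n(\Of))=\Hom_{\rm cont}(\pi_1(\oX),\GL_n(\C_p^{\flat}))/\mbox{conjugation}\;.
\]
With the additive group in place of $\GL_n$, such a formula follows from the primitive comparison theorem of Faltings and Scholze \cite{Sch2}. Thus we prove a non-abelian primitive comparison theorem for curves.

For $\Omega$ of characteristic zero the result applies to ordinary differential equations. In theorem \ref{conn} we construct exact and fully faithful tensor functors from categories of vector bundles with connection to continuous $p$-adic representations of $\pi_1(\oX)$. Every connection on $X$ is covered, for suitable untilts close to $\infty$. Hence every bundle satisfying Weil's condition yields $p$-adic representations once a connection is chosen. Deninger and Werner had asked for a construction with this range in \cite{DW1}, \S\,7\,{\bf d}. Their own functor cannot provide it, because it only sees semistable bundles. If $X$ has good reduction, the category of all convergent isocrystals on the special fibre embeds in the same way, at every point different from $\infty$.

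Let us compare this with earlier work. At $\infty$, the $\Os$-bundles are equivalent to Higgs bundles \cite{Fa2}, \cite{He}, and those which come from representations are semistable of degree zero. For Faltings' question about the converse see \cite{Xu} and \cite{XZ}. We do not address that question. Ansch\"utz, Le Bras, Rodr\'{\i}guez Camargo and Scholze \cite{ALRS} describe bundles on the relative Fargues--Fontaine curve as analytic $D$-modules away from $\infty$. They point out that the stack occurring there takes the place of the Betti stack in the complex theory. Our theorem confirms this analogy for curves, at each closed point. Bundles over $\Of$ with a Frobenius structure correspond to $\F_p$-local systems, cf.\ \cite{KL}. The known constructions of representations from connections also use additional structure or special hypotheses, such as a Frobenius and a filtration \cite{Fa1}, periodicity \cite{LSZ}, rigidity \cite{EG}, or \'etale local solvability \cite{An}.

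The proof produces a Frobenius structure modulo a small power of $p$ by a pigeonhole argument over finite rings. This idea goes back to Lange and Stuhler \cite{LS} and is also used in \cite{DW2}. That one should improve a lattice while pulling back by Frobenius was suggested by Langton's method \cite{La} and by the Higgs--de Rham flows of Lan, Sheng and Zuo \cite{LSZ}.

The sections are organized as follows.

In section 2 we reduce the theorem to the triviality of bundles on the absolute integral closure $\tX$ of $X$. In section 3 we prove a congruence for the degree of a line bundle which exists modulo a high power of a pseudo-uniformizer. It replaces the fact that flat line bundles have degree zero. In section 4 we deduce that a line bundle of positive degree can only be mapped into a given lattice with bounded precision. These two sections use the hypothesis on $\Omega$.

Section 5 contains a variant of the Tate--Sen method which is uniform in the lattice. With its help we construct in section 6 lattices for which the bound of section 4 is arbitrarily small. In section 7 we show that their Frobenius pullbacks are described, up to small errors, by Pl\"ucker coordinates in a fixed finite set. Two of them must nearly coincide, and this trivializes the bundle. Connections are treated in section 8, and section 9 lists some questions.

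\section{Bundles on the absolute integral closure}

Put $C=\C_p$ and $F=C^{\flat}$. Fix a compatible system of powers $p^a\in\oK$ for $a\in\Q$, and a homomorphism ${\bf e}:\Q\to\oK^*$ with kernel $\Z$. They define elements
\[
\vp^a=(p^a,p^{a/p},\ldots)\quad\mbox{and}\quad\ve^{\alpha}=({\bf e}(\alpha),{\bf e}(\alpha/p),\ldots)
\]
of $F$. An {\it untilt} is a perfectoid field $\Omega$ with an isomorphism $\Omega^{\flat}\cong F$. Let $\mm\subset\eo_{\Omega}$ be the maximal ideal of its ring of integers. We also write $\vp^a$ for $(\vp^a)^{\sharp}\in\Omega$, normalize valuations by $v(\vp)=1$, and put $q^{\alpha}=(\ve^{\alpha})^{\sharp}$. We say that $\Omega$ is {\it away from $\infty$} if $q=q^1$ is not a root of unity. Up to Frobenius this excludes only the untilt $C$.

\begin{theorem}\label{main}
Let $\Omega$ be an untilt away from $\infty$. Then $V\mapsto V\otimes_{\Omega}\Os$ is an exact tensor equivalence
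\[
\Rep_{\pi_1(\oX)}(\Omega)\longrightarrow\Bun(X_{C,v},\Os)
\]
from the category of continuous finite dimensional $\Omega$-representations to the category of $v$-locally free $\Os$-modules of finite rank.
\end{theorem}

From now on $\Omega$ is away from $\infty$. Twisting $\Omega^{\flat}\cong F$ by Frobenius does not change the sheaf of $\Omega$-algebras $\Os$. Up to section 7 we may therefore assume that $p\in\vp\eo_{\Omega}$. Put $\Oh_a=\Osp/\vp^a$ for rational $a>0$. Then
\[
\Oh_a=\Ofp/\vp^a=\Oh^+/p^a\quad\mbox{for }a\le1\;.
\]

Fix an algebraic closure $\overline{K(X)}\supset\oK$ of the function field, and put
\[
\Pi=\Gal(\overline{K(X)}/K(X))\;\supset\;G=\Gal(\overline{K(X)}/\oK(X))\;.
\]
A {\it model} is an integral normal flat projective $\eo_K$-scheme whose function field is a finite extension of $K(X)$ in $\overline{K(X)}$. It is {\it good} if it is regular and strictly semistable over the integers of its field of constants, and the components of its special fibre are geometrically irreducible. The good models are cofinal. A good model of $X$ itself is covered by {\it charts}, i.e.\ by open affines which are \'etale over $\eo_K[x,y]/(xy-\pi)$, where $\pi$ is a prime element of $K$.

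Let $\tX$ be the adic generic fibre of the $p$-adically completed normalization of a model in $\overline{K(X)}$. It is a perfectoid space over $C$ whose completed residue fields are algebraically closed. The group $\Pi$ acts on $\tX$ and on $\Of$, and $G$ acts on $\Os$. To {\it replace $X$ by a covering} means to replace $K(X)$ by a finite extension and $K$ by its field of constants. This shrinks $\Pi$ and $G$ and does not change $\tX$.

For an open subset $U$ of a model we write $\tU$ for its preimage in $\tX$. The points above the generic points of the special fibre of $U$ are called the {\it generic points} of $\tU$. The points above $X(\oK)$ are called {\it classical}. We use the following standard facts, cf.\ \cite{Sch1}, \cite{SW} \S\,17.1 and \cite{Za} Chapter 6.

\begin{itemize}
\item The ringed space $(\tX,\Oh_1)$ is the projective limit of the reductions modulo $p$ of all models. So data of finite presentation over $\Oh_1$ come from a model. The classical points are dense for the constructible topology.
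\item If $U$ is affine, then $\tU$ is affinoid perfectoid. A function in $\Of(\tU)$ which is integral at the generic points is integral everywhere. On an affinoid perfectoid space, sections of $\Oh_a$ lift to $\Osp$ after multiplication by any element of $\mm$, and $\mm$ kills the higher $v$-cohomology of $\Oh_a$.
\item The maps $\tX\to X_C$ and $G\times\tX\to\tX\times_{X_C}\tX$ are $v$-coverings, and similarly for $X$ and $\Pi$. On open subsets of $\tX$, the analytic topology and the $v$-topology give the same $\Os$-bundles and the same sections of $\Oh_a$. Hence invariant sections on $\tX$ are the same as $v$-sections on the base.
\end{itemize}

Sheaves on $\tX$ are always taken in the analytic topology, and all group actions are continuous.

\begin{lemma}\label{coh}
a) We have $H^0(\tX,\Oh_a)=\eo_{\Omega}/\vp^a$ and $H^1(\tX,\Oh_a)=0$. Moreover $H^2(\tX,\Fh)=0$ for every abelian sheaf $\Fh$, and every locally constant sheaf with finite stalks on $\tX$ is constant.\\
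b) A vector bundle over $\Osp$ or $\Oh_a$ on $\tX$ is free if it is free modulo $\mm$.
\end{lemma}

\begin{proof}
a) By d\'evissage we may assume that $a\le1$. The assertion on $H^0$ holds on good models. For a model $\Yh$ we have $H^1(\Yh,\Oh/p^a)=H^1(\Yh,\Oh)/p^a$. By the main theorem of \cite{Bh}, the higher coherent cohomology of a proper scheme becomes divisible by $p$ on an alteration. This gives the vanishing of $H^1$ in the limit. The special fibres are noetherian of dimension one, so that $H^2$ vanishes. A finite locally constant sheaf comes from a finite \'etale covering of some special fibre. This covering lifts to the model and hence splits on $\tX$.

b) A basis modulo $\mm$ comes from a basis modulo some $\vp^{b}$ with $b>0$. By a) it can be lifted step by step, and $\Osp$ is $\vp$-adically complete.
\end{proof}

Let $M$ be an $\Os$-bundle of rank $n$ on $X_{C,v}$. Its restriction to $\tX$ is also called $M$. It carries an action of $G$, and the stabilizer of a classical point acts trivially on the fibre at that point.

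\begin{lemma}\label{red}
To prove theorem \ref{main} it suffices to show that every $M$ is free on $\tX$.
\end{lemma}

\begin{proof}
We have $H^0(\tX,\Os)=\Omega$ by lemma \ref{coh}, so the functor is fully faithful. If $M$ is free, then $V=H^0(\tX,M)$ is a continuous representation of $G$ which maps isomorphically to the fibre at each classical point. So the inertia groups of all closed points of $\oX$ act trivially, and $V$ is a representation of $\pi_1(\oX)$. The $G$-equivariant isomorphism $V\otimes\Os\to M$ descends to $X_{C,v}$.
\end{proof}

A {\it lattice} is a locally free $\Osp$-submodule $W$ of $M$ on $\tX$ with $W[1/\vp]=M$. The stalks of $\Oh_a$ are quotients of valuation rings. Hence a locally finitely generated submodule of $M$ which contains a lattice is a lattice. Fix once and for all a non-constant function $T\in K(X)$. We call a $G$-stable lattice $W$ {\it adapted} if there are a good model $\eX$ of $X$, on which $T$ is a morphism to $\mathbb{P}^1$, and a vector bundle $\Eh$ on $\eX\otimes\Z/p$, together with a $G$-equivariant isomorphism $W/\vp\cong\Eh\otimes\Oh_1$.

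\begin{lemma}\label{lat}
Lattices exist. Every lattice becomes adapted after replacing $X$ by a covering.
\end{lemma}

\begin{proof}
Cover $\tX$ by finitely many affinoids $V$ on which $M$ is free. For the existence it suffices to extend a lattice from a quasi-compact open subset of $V$ to $V$. After scaling, the lattice is given by a locally finitely generated submodule of $\Oh_a^n$. The ringed space $(V,\Oh_a)$ is the limit of the admissible blow-ups of $\Osp(V)$, taken modulo $\vp^a$. On a quasi-compact and quasi-separated scheme, quasi-coherent subsheaves of finite type extend from quasi-compact open subsets. This gives the extension.

By continuity a lattice $W$ is stable under an open subgroup of $G$. The bundle $W/\vp$ comes from a model, and finitely many local bases of it are fixed by an open subgroup. This proves the second assertion.
\end{proof}

\section{Line bundles and their degrees}

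Let $X^{\rm an}$ be the Berkovich space of $X_C$ with its path metric, cf.\ \cite{BPR}. A {\it model function} on $X^{\rm an}$ is a continuous function which factors through the retraction to a finite graph with vertices of type $2$, is affine on the edges and has rational values at the vertices. Let $\Delta_z\psi$ be the sum of the outgoing slopes of $\psi$ at $z$.

Let $N$ be a line bundle on $\tX$ over $\Osp$ or $\Oh_a$, with an action of $G$. Modulo $\mm$ it comes from the geometric special fibre of a good model, with generic fibre $Y$ say. For a point $z$ of type $2$, let $\deg_zN$ be the sum of the degrees on the components above $z$, divided by the degree of $\overline{Y}\to\oX$. Put $\deg N=\sum_z\deg_zN\in\Q$.

By tilting, the sheaf $\Oh^{\sharp*}/(1+\mm\Osp)$ on $\tX$ is the same for all untilts. So the $G$-stable invertible fractional ideals of $\Osp$ correspond to the vertical $\Q$-divisors on the models of $\oX$, that is, to the model functions. We write $\Ih_{\psi}$ for the ideal whose local generators have valuation $\psi$. Intersection theory on the special fibre gives
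\[
\deg_z\Ih_{\psi}^{-1}=\Delta_z\psi\;.
\]

\begin{lemma}\label{slope}
a) Let $\Delta_z\psi\le\nu(z)$ for all $z$, where $\nu\ge0$ has total mass $\mu$. Then all slopes of $\psi$ have absolute value at most $\mu$. If $\Delta\psi\le0$ on an open disc, then $\psi$ is non-decreasing and concave along every path leading from the boundary point into the disc.\\
b) Let $N$ be a line bundle and $P$ a vector bundle over $\Oh_g$, and let $A$ be a line bundle modulo $\mm$, all with $G$-action. Assume that $P^{\vee}\otimes A$ is globally generated. Consider a finite $G$-stable set of homomorphisms $N\to P$, and let $\Ih_{\psi}$ be generated by $\vp^g$ and their coordinates. Then
\[
\deg_zN+\Delta_z\psi\le\deg_zA\;\mbox{ if }\psi(z)<g\;,\qquad\Delta_z\psi\le0\;\mbox{ if }\psi(z)=g\;.
\]
For this the data need only be given over a neighbourhood of $z$.
\end{lemma}

\begin{proof}
a) For general $c$, the absolute values of the slopes at the points where $\psi=c$ add up to $\sum_{\psi(z)<c}\Delta_z\psi\le\mu$. The slope in the direction of an open disc $B$ equals $-\sum_{z\in B}\Delta_z\psi$.

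b) If $\psi(z)<g$, then on each component above $z$ one of the homomorphisms induces a non-zero map
\begin{equation}\label{nonzero}
N\otimes\Ih_{\psi}^{-1}\longrightarrow P\quad\mbox{modulo }\mm\;.
\end{equation}
Its composition with a suitable map $P\to A$ is still non-zero. If $\psi(z)=g$, then $\psi$ has a maximum at $z$.
\end{proof}

Choose compatible powers $T^{\alpha}\in\overline{K(X)}$ for $\alpha\in\Q$, and put $[T]^{\alpha}=(T^{\alpha},T^{\alpha/p},\ldots)^{\sharp}$. Let $L^{\alpha}$ be the $\Osp$-line bundle on $\tX$ with bases $e_0$ on $|T|\le1$ and $e_{\infty}$ on $|T|\ge1$, glued by $e_{\infty}=[T]^{\alpha}e_0$. We let $G$ act on it by fixing $e_0$. In the same way $\Pi$ acts on $L^{\alpha}/\vp$. For $\alpha>0$ the bundle $L^{\alpha}$ is generated by two global sections. Modulo $\vp$, the bundle $L=L^1$ is $T^*\Oh(1)$. In particular $\deg_zL\ge0$ and $\deg L=\deg T$.

We call a $G$-action on an $\Oh_a$-module {\it unramified} if the stabilizer of each classical point acts trivially on the stalk. This holds for subbundles of $W/\vp^a$ if $W$ is a $G$-stable lattice.

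\begin{prop}\label{line}
Let $N$ be a line bundle over $\Oh_a$ with $G$-action.\\
a) If $\deg_zN=0$ for all $z$, then $N$ is free on $\tX$.\\
b) If the action is unramified, then $q^{\deg N}\equiv1\bmod\vp^a$.
\end{prop}

\begin{proof}
a) Modulo $\mm$, the bundle comes from a line bundle on a projective curve over $\overline{\F}_p$ with degree zero on each component. So it has finite order. The stalks of $\Osp/\mm$ are valuation rings with algebraically closed fields of fractions. Hence the sheaf of units is divisible, and its $w$-torsion is the constant sheaf $\mu_w(\overline{\F}_p)$. The first cohomology of this sheaf vanishes by lemma \ref{coh} a). So $N$ is free modulo $\mm$, and lemma \ref{coh} b) applies.

b) Put $\alpha=\deg N/\deg T$. The function $\alpha\deg_zL-\deg_zN$ has total mass zero, so it equals $\Delta_z\psi$ for a model function $\psi$. By a) we have $N\cong(L^{\alpha}\otimes\Ih_{\psi})/\vp^a$. The two actions of $G$ differ by a character $\chi:G\to(\eo_{\Omega}/\vp^a)^*$ with open kernel. At a pole of $T$ of order $k$, the generator of inertia determined by ${\bf e}$ multiplies $e_{\infty}$ by $q^{-k\alpha}$. At the other classical points inertia acts trivially on the fibre of $L^{\alpha}$, and it always acts trivially on those of $N$ and $\Ih_{\psi}$. The product of the local monodromies of an abelian covering of $\oX$ is $1$. For $\chi$ this says that $q^{\alpha\deg T}\equiv1\bmod\vp^a$.
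\end{proof}

\begin{cor}\label{deg}
a) For each $\mu>0$ there is an $a$ such that no line bundle $N$ over $\Oh_a$ with unramified $G$-action satisfies $0<\deg N\le\mu$.\\
b) The bundle $\det M$ contains a lattice $N_0$ which is free on $\tX$.
\end{cor}

\begin{proof}
a) Let $0<\alpha\le\mu$. If $\alpha\notin\Z[1/p]$, then $q^{\alpha}\not\equiv1\bmod\mm$. Otherwise $\alpha$ is $p^k$ times an integer prime to $p$, with $p^k\le\mu$. Then $v(q^{\alpha}-1)=v(q^{p^k}-1)$. This number is finite, since $\Omega$ is away from $\infty$, and it increases with $k$. So $v(q^{\alpha}-1)$ is bounded.

b) For an adapted lattice $W$ we get $q^{\deg\det W}=1$, so that $\deg\det W=0$. Hence $\Ih_{\psi}\det W$ is free for a suitable $\psi$.
\end{proof}

\section{A bound for positive sections}

A {\it positive section} of an $\Osp$-module $\Fh$ on $\tX$ is a homomorphism $L^{\alpha}\to\Fh$ with $\alpha>0$. We say that a lattice $W$ has {\it defect} $\le d$ if $\vp^d$ kills all positive sections of $M/W$. This notion does not change when $X$ is replaced by a covering. We are going to show that the defect is always finite. The first step is a Poincar\'e lemma.

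\begin{lemma}\label{disc}
There is an integer $\kappa>0$ with the following properties. Let $D$ be a closed disc over $C$ and $D'$ a closed subdisc at distance $\kappa$ from the boundary point of $D$.\\
a) For $a>1$, every $f\in H^0_v(D,\Oh_a)$ is constant modulo $\vp^{a-1}$ on $D'$.\\
b) The image of $H^1_v(D,\Oh_1)\to H^1_v(D',\Oh_1)$ is killed by $\vp^{1/2}$.
\end{lemma}

\begin{proof}
Choose a coordinate $u$ with $D=\{|u|\le1\}$ and $1\in D'$. Let $\mathbb{T}_{\infty}$ be the perfectoid covering of the circle $|u|=1$ given by the $p$-power roots of $u$. The ring $\Osp(\mathbb{T}_{\infty})$ has the topological basis $[u]^{\alpha}$ with $\alpha\in\Z[1/p]$. A generator $\gamma$ of $\Z_p(1)$ multiplies $[u]^{\alpha}$ by $q^{\alpha}$. We claim that for large $\kappa$
\begin{equation}\label{est}
|[u]^{\alpha}-1|\le|q^{\alpha}-1|\quad\mbox{above }D'\mbox{, for all }\alpha\;.
\end{equation}
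At a point above $D'$ we have $u^{\flat}=\ve^bw$ with $b\in\Z$, where $w$ tends uniformly to $1$ as $\kappa\to\infty$. It suffices to show that $r_k=|(w^{p^k})^{\sharp}-1|$ is less than $s_k=|q^{p^k}-1|>0$ for all $k\in\Z$. For $k\ll0$ we have $s_k=|\ve-1|^{p^k}>|\vp|$ and $r_k\le\max(|w-1|^{p^k},|\vp|)$. Finitely many further values of $k$ are dealt with by increasing $\kappa$. Once $r_k<s_k$ and $s_k$ is small, both sequences continue by the same rule, which is $r\mapsto|p|r$ in characteristic zero and $r\mapsto r^p$ in characteristic $p$. This proves (\ref{est}).

a) On $\mathbb{T}_{\infty}$ we have $\vp f=\sum c_{\alpha}[u]^{\alpha}$ with $(q^{\alpha}-1)c_{\alpha}\equiv0\bmod\vp^a$. By (\ref{est}), $\vp f=\sum c_{\alpha}$ on $D'$.

b) After multiplication by $\vp^{1/2}$, a class is given on the circle by a cocycle $\gamma\mapsto\sum c_{\alpha}[u]^{\alpha}$. Above $D'$ a term with $\alpha\ne0$ is the coboundary of $c_{\alpha}([u]^{\alpha}-1)/(q^{\alpha}-1)$. The term with $\alpha=0$ is a multiple of the Kummer class of $u$ modulo $p$. It vanishes on $D'$, since $u$ is a $p$-th power there for large $\kappa$.
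\end{proof}

Let $W$ be adapted, and let $\Sigma\subset X^{\rm an}$ be the skeleton of $\eX$. Its complement is a disjoint union of open discs. The {\it depth} of a point is its distance from $\Sigma$. The depth of a disc in the complement is that of its boundary point.

\begin{cor}\label{basis}
For every $a$ there is an integer $R>0$ such that $W/\vp^a$ has a $G$-invariant basis over every closed disc of depth $R$.
\end{cor}

\begin{proof}
For $a=1$ this holds because $W$ is adapted. Take an invariant basis modulo $\vp^a$ over $D$, where $a\ge1$. The obstructions to lifting it modulo $\vp^{a+1}$ lie in $H^1_v(D,\Oh_1)^n$. So over $D'$ the basis lifts after multiplication by $\vp^{1/2}$. Dividing the lift by $\vp^{1/2}$, we get an invariant basis modulo $\vp^{a+1/2}$.
\end{proof}

\begin{prop}\label{gap}
Let $W$ be an adapted lattice. There is a $g_0>0$ such that for $g\ge g_0$ the following holds. If $\sigma$ is a positive section of $W/\vp^g$ with $\sigma\wedge\gamma\sigma=0$ for all $\gamma\in G$, then $\sigma$ vanishes modulo $\mm$.
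\end{prop}

\begin{proof}
Choose an ample $A$ on $\eX$ such that $\Eh^{\vee}\otimes A$ is globally generated, and put $\mu=\deg A$. Take $a$ from corollary \ref{deg} a). Put $\kappa_1=\kappa+1$ and $a'=2a+2\mu\kappa_1+1$, and let $R$ belong to $a'$ as in corollary \ref{basis}. Finally put
\[
c=\mu(\mathrm{diam}\,\Sigma+R+\kappa_1)\quad\mbox{and}\quad g_0=a'+2c\;.
\]

Assume that $\sigma:L^{\alpha}\to W/\vp^g$ is a counterexample. Let $\psi$ be attached to the conjugates of $\sigma$ as in lemma \ref{slope} b). Then $\min\psi=0$ and $\Delta_z\psi\le\deg_zA$, and $\deg_zA$ vanishes outside $\Sigma$. By lemma \ref{slope} a) the minimum is attained on $\Sigma$, and $\psi\le c$ at all points of depth at most $R+\kappa_1$. There are only finitely many open discs $B$ of depth $R+\kappa_1$ on which $\psi$ is not constant. Let $V$ be their complement, a quasi-compact analytic domain. We have $\psi\le c$ on $V$. Divide the conjugates of $\sigma$ by a local generator of $\Ih_{\psi}$. Their exterior products vanish modulo $\vp^{g-2c}$. So over $V$ they generate a $G$-stable line subbundle $N$ of $W/\vp^{a'}$.

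We now extend $N/\vp^a$ across the discs $B$. Let $z_1$ be the boundary point of such a disc. Let $D_1\supset B$ be the closed disc with boundary point $z_1$, and let $D_0\supset D_1$ be the closed disc of depth $R$, with boundary point $z_0$. Fix an invariant basis of $W/\vp^{a'}$ over $D_0$. After renumbering, $N$ is generated by an invariant vector $(1,f_2,\ldots,f_n)$ over all but finitely many residue classes of $D_1$. By lemma \ref{disc} a) there is a closed disc $D_2\subset V\cap D_1$ at distance $\kappa_1$ from $z_1$ on which the $f_i$ are constant modulo $\vp^{a'-1}$. These constants define a free line subbundle $N'$ of $W/\vp^{a'-1}$ over all of $D_0$.

We have $\psi\ge\psi(z_0)$ on $D_0$. So over $D_0$ we can form $\vp^{-\psi(z_0)}\sigma$ and project it to the trivial bundle $(W/\vp^{a'-1})/N'$. Let $\psi'$ be attached to the conjugates of this projection. Then $\Delta\psi'\le0$ on the residue classes of $D_0$, and $\psi'(z_0)\ge0$, while $\psi'=a'-1$ on $D_2$. Since $z_1$ is the midpoint between $z_0$ and $D_2$, lemma \ref{slope} a) gives $\psi'\ge(a'-1)/2$ on $D_1$. On $V\cap D_1$ we have $\psi-\psi(z_0)\le\mu\kappa_1$. Hence $N$ and $N'$ agree there modulo $\vp^a$, because $a=(a'-1)/2-\mu\kappa_1$. Gluing, we obtain a $G$-stable line subbundle $N$ of $W/\vp^a$ on $\tX$.

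We claim that $\deg_zN\ge\alpha\deg_zL+\Delta_z\psi$ for all $z$. For $z\in V$ this holds because the map (\ref{nonzero}) takes values in the subbundle $N$. For $z\in B$ both degrees vanish and $\Delta_z\psi\le0$. Summing over $z$ we get $\deg N>0$. On the other hand $N^{-1}\otimes A$ is globally generated modulo $\mm$, so that $\deg N\le\mu$. This contradicts the choice of $a$.
\end{proof}

\begin{theorem}\label{finite}
Every lattice has finite defect.
\end{theorem}

\begin{proof}
We may assume that $W$ is adapted. Choose $g_0$ as in proposition \ref{gap} for all exterior powers of $W$ at once. Let $s$ be a positive section of $M/W$, and let $W'\supset W$ be the lattice generated by its finitely many conjugates. For $0\le j\le n$ let $D_j$ be minimal with $\Lambda^jW'\subset\vp^{-D_j}\Lambda^jW$, and put $D_{n+1}=D_n$. The numbers
\[
g_j=2D_j-D_{j-1}-D_{j+1}\quad(1\le j\le n)
\]
have the sum $D_1$, and $\vp^{D_1}s=0$. So it suffices to show that $g_j<g_0$ for all $j$.

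Assume that $g_j\ge g_0$. Since $D_{j+1}\ge D_j$, we have $D_j-D_{j-1}\ge g_j$. Exterior products of $j$ conjugates of $s$ are well defined modulo $\vp^{-D_{j-1}}\Lambda^jW$, and they generate $\Lambda^jW'$ modulo this lattice. So one of them, multiplied by $\vp^{D_j}$, is a positive section $\sigma$ of $\Lambda^jW/\vp^{g_j}$ which is non-zero modulo $\mm$.

At a classical point let $d_1,\ldots,d_n$ be the valuations of the elementary divisors of $W'/W$, and put $d_I=\sum_{i\in I}d_i$. If $I\ne J$ have $j$ elements and $i\in I\setminus J$, then
\[
d_I+d_J=d_{I\setminus\{i\}}+d_{J\cup\{i\}}\le D_{j-1}+D_{j+1}\;.
\]
Hence $\Lambda^2(\Lambda^jW')\subset\vp^{-D_{j-1}-D_{j+1}}\Lambda^2(\Lambda^jW)$. This implies $\sigma\wedge\gamma\sigma=0$ in $\Lambda^2(\Lambda^jW/\vp^{g_j})$, contrary to proposition \ref{gap}.
\end{proof}

\section{Decompletion of invariant lattices}

This section is independent of $\Omega$. It adapts the method of Tate \cite{Ta} and Sen, in the relative form of \cite{AB}.

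Let $U$ be a chart of a good model of $X$. Adjoining the $p$-power roots of unity and of $x$ to its adic generic fibre, we get an affinoid perfectoid covering $U_{\infty}$ with group
\[
\Gamma=\Z_p(1)\rtimes\Gamma_0\;,\quad\Gamma_0=\Gal(K(\mu_{p^{\infty}})/K)\;.
\]
Fix a map $\tU\to U_{\infty}$ over $U$. There is only one point of $U_{\infty}$ above each generic point of the special fibre. So the stabilizer $\Pi_{\eta}$ of a generic point $\eta$ of $\tU$ maps onto $\Gamma$.

We recall the tilt of $U_{\infty}$. Let $E_0$ be the field of norms of $K(\mu_{p^{\infty}})$. It is finite and separable over $\F_p((\ve-1))$. Put $E_l=E_0^{1/p^l}$, and let $E_{\infty}$ be the completion of the union. For large $l$ there is a $\tau\in E_l$ with $\tau^{\sharp}/\pi$ a principal unit of $C$. The special fibre of $U$, base changed to the residue field of $E_l$, lifts uniquely to a $\tau$-adically complete \'etale algebra $S_l$ over $\eo_{E_l}\langle x,y\rangle/(xy-\tau)$. Put $B_l=S_l[1/\tau]$. Then $\Of(U_{\infty})$ is the completed perfection of $B_l$, with $S_l$ as the unit ball of $B_l$.

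The group $\Gamma$ preserves $S_l$. The subgroup $\Gamma_0$ fixes $x$. A generator $\gamma_1$ of $\Z_p(1)$ is $E_l$-linear and sends $x^{\alpha}$ to $\ve^{\alpha}x^{\alpha}$. By the uniqueness of \'etale liftings, the operator norms on $B_l$ satisfy
\begin{equation}\label{norms}
\|\gamma_1-1\|\le|\ve-1|\quad\mbox{and}\quad\|\gamma-1\|\to0\;\mbox{ for }\gamma\to1\;.
\end{equation}
The same holds on the completed residue field $\K_l$ of $B_l$ at $\eta$. This field is discretely valued, with the same prime elements as $E_l$. Its completed algebraic closure $\LL$ is the completed residue field of $\Of$ at $\eta$.

We say that a normed space with an isometric group action has {\it no almost invariant vectors} if $|f|\le c\sup_{\gamma}|\gamma f-f|$ for some constant $c$ and all $f$. If a closed invariant subspace and the quotient by it have this property, then so does the whole space, with a constant depending only on the two given ones.

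\begin{lemma}\label{TS}
For large $k$, the $\Gamma$-space $\Of(U_{\infty})/B_k$ and the $\Pi_{\eta}$-spaces $\LL/\K_k$ have no almost invariant vectors.
\end{lemma}

\begin{proof}
Put $B_{\infty}=B_l\widehat{\otimes}_{E_l}E_{\infty}$. Then $\Of(U_{\infty})$ is the completed orthogonal sum of the $x^{\alpha}B_{\infty}$ for $\alpha\in\Z[1/p]\cap[0,1)$. For $\alpha\ne0$ we have $|\ve^{\alpha}-1|\ge|\ve^{1/p}-1|>|\ve-1|$. By (\ref{norms}), $\gamma_1-1$ multiplies the norms on $x^{\alpha}B_{\infty}$ by $|\ve^{\alpha}-1|$. This settles $\Of(U_{\infty})/B_{\infty}$.

The element $\ve$ is a $p$-basis of $E_0$. Hence the $\ve^{\beta}$, for $\beta$ in a set of representatives of $\Z[1/p]/p^{-l}\Z$, form a topological basis of $E_{\infty}$ over $E_l$. The norm is equivalent to the maximum norm in this basis, because the constants $c^{1/p^k}$ for the steps $E_{k+1}/E_k$ have a finite product. So $B_{\infty}$ is the completed sum of $B_l$ and of the $\Gamma_0$-stable subspaces
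\[
Y_k=\bigoplus_{|\beta|_p=p^k}\ve^{\beta}B_l\quad(k>l)\;,
\]
and $B_k=B_{k-1}\oplus Y_k$. For large $k$ there is a $\gamma\in\Gamma_0$ with cyclotomic character $1+p^k$, and $\|\gamma-1\|<|\ve-1|$ on $B_l$. The formula
\[
(\gamma-1)(\ve^{\beta}f)=\ve^{\beta}\big((\ve^{p^k\beta}-1)\gamma f+(\gamma f-f)\big)
\]
shows that $\gamma-1$ multiplies the maximum norm on $Y_k$ by $|\ve-1|$. This settles $B_{\infty}/B_k$.

The same two steps apply to the completed perfection $\K'$ of $\K_l$. Finally $\LL/\K'$ has no almost invariant vectors by the theorem of Ax \cite{Ax}.
\end{proof}

Fix such a $k$ and drop it from the notation. Thus we have $S\subset B\subset\K$, and a prime element $t$ of $E=E_k$.

\begin{cor}\label{AST}
Let $V$ be an open subset of a model, $H\subset\Pi$ an open subgroup fixing the function field of this model, and $0<a'<a\le1$. Then there is a good model $\Yh$ above the given one such that every $H$-invariant section of $\Oh_a$ over $\widetilde{V}$ is, modulo $\vp^{a'}$, a section of $\Oh_{\Yh}/p^{a'}$.
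\end{cor}

\begin{proof}
By normality, sections of $\Oh_{\Yh}/p^{a'}$ are determined by their pullbacks to $\tX$. So the assertion is local, and after replacing $X$ by a covering we may assume that $H=\Pi$ and that $V=U$ is a chart. Let $a'<a''<a$. An invariant section is given modulo $\vp^{a''}$ by some $f\in\Ofp(U_{\infty})$ with $|\gamma f-f|\le|\vp|^{a''}$ for all $\gamma$. Lemma \ref{TS}, applied to $f^{p^j}$, shows that the distance from $f$ to $S^{1/p^j}$ is at most $c^{1/p^j}|\vp|^{a''}$. Fix $j$ such that this is less than $|\vp|^{a'}$. The image of $S^{1/p^j}$ in $H^0(\tU,\Oh_{a'})$ is a finitely generated ring, and its generators come from a model.
\end{proof}

A {\it generic lattice} $\Lambda$ of rank $n$ on $\tU$ is a $\Pi$-stable family of open bounded $\eo_{\LL}$-submodules of $\LL^n$, one for each generic point. Here $\Pi$ acts on the coordinates. Let $\Lambda^{\vee}$ consist of the linear forms which are integral on $\Lambda$. For $v\in\Of(\tU)^n$ we write $v\in\Lambda$ if this holds at all generic points. The essential feature of the next result is that $H$ does not depend on $\Lambda$.

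\begin{prop}\label{unif}
Given $n$ and $\delta>0$, there are an open subgroup $H\subset\Pi$ and a $\theta\in\eo_F$ with $v(\theta)\le\delta$ such that the following holds. For every generic lattice $\Lambda$ of rank $n$ there are finitely many vectors $v_i\in\Lambda$ and linear forms $w_i\in\Lambda^{\vee}$, with coordinates in $\Of(\tU)$, such that
\[
\sum v_i\otimes w_i=\theta\cdot\id\;,\quad\gamma v_i-v_i\in\vp\Lambda\;,\quad\gamma w_i-w_i\in\vp\Lambda^{\vee}\quad\mbox{for }\gamma\in H\;.
\]
\end{prop}

\begin{proof}
At a generic point $\eta$ put $\Lambda_0=\Lambda\cap\K^n$. We first show by induction that there is an integer $c_n$, independent of $\Lambda$, with
\begin{equation}\label{cn}
t^{c_n}\Lambda\subset\eo_{\LL}\Lambda_0\;.
\end{equation}
Put $\Lambda'=\Lambda\cap\LL^{n-1}$. Choose $v=\lambda(w,1)\in\Lambda$, with $\lambda$ a power of $t$ and $w\in\LL^{n-1}$, such that $t\Lambda\subset\eo_{\LL}v+\Lambda'$. For $\gamma\in\Pi_{\eta}$ we have $\gamma v-(\gamma\lambda/\lambda)v\in\Lambda'$. Hence
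\[
\gamma w-w\in\lambda^{-1}\Lambda'\subset\Lambda'':=\lambda^{-1}t^{-c_{n-1}}\eo_{\LL}\Lambda'_0\;.
\]
The invariant lattice $\Lambda''$ has a triangular basis in $\K^{n-1}$. So $\LL^{n-1}/\K^{n-1}$, normed by $\Lambda''$, is a successive extension of $n-1$ rescaled copies of $\LL/\K$. By lemma \ref{TS} we get $w\in\K^{n-1}+t^{-c}\Lambda''$ with $c\ge0$ independent of $\Lambda$. Thus $t^{c+c_{n-1}}v\in\Lambda_0+\eo_{\LL}\Lambda'_0$, which proves (\ref{cn}).

Let $D$ be the set of vectors in $B^n$ which lie in $\Lambda_0$ for every $\eta$. This is a reflexive module over the two-dimensional normal ring $S$, whose completions at the $\eta$ are the $\Lambda_0$. It is free at the regular points of $S$. At a singular point the completion of $S$ is the hypersurface $h=xy-\tau=0$ in a power series ring in $t,x,y$. There $D$ is the cokernel of $\phi$ for a matrix factorization $\phi\phi'=\phi'\phi=h$. Differentiating with respect to $x$, we see that multiplication by $y$ on $D$ factors through a free module. Hence $\tau=xy$ kills the cokernel of $D\otimes D^{\vee}\to\mathrm{End}\,D$. Write $\tau\cdot\id=\sum v_i\otimes w_i'$. By (\ref{cn}), the forms $w_i=t^{c_n}w'_i$ lie in $\Lambda^{\vee}$, and $\sum v_i\otimes w_i=t^{c_n}\tau\cdot\id$.

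Let $N\ge1$. By (\ref{norms}) there is an open subgroup $\Gamma'\subset\Gamma$ with $\|\gamma-1\|\le|t|^N$ on $\K$ for all $\gamma\in\Gamma'$. Such a $\gamma$ acts trivially on the graded pieces of $\Lambda_0/t^N\Lambda_0$ for the coordinate flag. So $(\gamma-1)^n=0$ on this $\F_p$-vector space, and hence $\gamma^{p^n}=1$. The same applies to $t^{c_n}\Lambda_0^{\vee}$. The $p^n$-th powers of the elements of $\Gamma'$ contain an open subgroup of the $p$-adic Lie group $\Gamma$. Let $H$ be its preimage in $\Pi$.

This proves the assertion with $\theta=t^{c_n}\tau$, and with any prescribed power of $\vp$ in the congruences. Choose $j$ with $v(t^{c_n}\tau)\le p^j\delta$, and prescribe $\vp^{p^j}$. Now apply the result to the image of $\Lambda$ under the $j$-th power of Frobenius, and take $p^j$-th roots of all coordinates.
\end{proof}

\section{Lattices of small defect}

If an $\Oh_1$-module $\Fh$ is generated by finitely many positive sections, then it is a quotient of a sum of copies of $L^{\alpha}/\vp$ for all small $\alpha>0$. So lemma \ref{coh} gives
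\begin{equation}\label{van}
H^1(\tX,\Fh\otimes L^{-\alpha})=0\quad\mbox{for all small }\alpha>0\;.
\end{equation}

Let $W$ be an adapted lattice and $W_0=\vp^{-1/2}W$. We identify $W_0/\vp W_0$ with $\Eh\otimes\Oh_1$. In this way the whole group $\Pi$ acts on it. Let $W^{\natural}$ be the module between $W$ and $W_0$ such that $W^{\natural}/W$ is generated by all positive sections of $W_0/W$. An {\it enlargement} of $W$ is a lattice $W'$ such that $W'/W$ is generated by a finite $\Pi$-stable set of these sections. Thus $W^{\natural}$ is the filtered union of the enlargements.

We only use charts $U$ of $\eX$ on which $\Eh$ has a basis and $T$ or $T^{-1}$ is regular. For a module $W'$ between $W$ and $W_0$, let $W'_U\subset(\Ofp)^n$ be the preimage of $W'/\vp W_0\subset\Oh_1^n$ on $\tU$. The stalks of $W^{\natural}_U$ define a generic lattice $\Lambda$.

\begin{lemma}\label{hartogs}
a) If $v\in\Of(\tU)^n$ lies in $\Lambda$, then $v$ is a section of $W^{\natural}_U$.\\
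b) If a linear form $w$ with coordinates in $\Of(\tU)$ lies in $\Lambda^{\vee}$, then $\vp^{\delta}w$ is integral on $W^{\natural}_U$ for every $\delta>0$.
\end{lemma}

\begin{proof}
a) The vector $v$ is integral, so it defines a section of $W_0/W$ over $\tU$. By quasi-compactness there is an enlargement $W'$ which contains it on a neighbourhood of all generic points. Such a neighbourhood contains the preimage of a dense open subset of the special fibre of $U$. So the class of $v$ in $W_0/W'$ is supported above finitely many closed points. As $L^{\alpha}$ is trivial on $\tU$, this class extends by zero to a homomorphism $L^{\alpha}\to W_0/W'$ on $\tX$. For small $\alpha>0$ it lifts to a positive section of $W_0/W$, by (\ref{van}) for $W'/W$. Hence $v$ lies in $W^{\natural}$.

b) A positive section of $W_0/W$ is given over $\tU$, after multiplication by $\vp^{\delta}$, by a vector $v\in\Ofp(\tU)^n$, and $v\in\Lambda$. The function $\langle w,v\rangle$ is integral at the generic points, hence everywhere. The same applies to the generators of $W_U=\vp^{1/2}(\Ofp)^n$.
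\end{proof}

\begin{prop}\label{small}
a) For every $\delta>0$ there is an enlargement $W'$ with $\vp^{\delta}W^{\natural}\subset W'$.\\
b) If $W$ has defect $\le d$, then such a $W'$ has defect $\le\max(d-\frac12,0)+\delta$.\\
c) There is a lattice in $M$ of defect $\le\frac12$.
\end{prop}

\begin{proof}
a) Cover $\eX$ by finitely many charts, and apply proposition \ref{unif} to $\Lambda$ with $\delta/2$. By lemma \ref{hartogs} a) all the $v_i$ lie in one enlargement $W'$. For a local section $s$ of $W^{\natural}_U$, the sum $\vp^{\delta/2}\theta s=\sum\langle\vp^{\delta/2}w_i,s\rangle v_i$ lies in $W'_U$ by lemma \ref{hartogs} b).

b) Let $s:L^{\alpha}\to M/W'$ be a positive section. Since $L^{\alpha-\alpha'}$ is globally generated for $\alpha'<\alpha$, we may assume that $\alpha$ is small. By (\ref{van}), $s$ lifts to $M/W$. After multiplication by $\vp^{\max(d-1/2,0)}$ the lift takes values in $W_0/W$, hence in $W^{\natural}/W$.

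c) Start with theorem \ref{finite}, and apply lemma \ref{lat} and b) with $\delta=\frac14$ repeatedly.
\end{proof}

\section{Periodicity under Frobenius}

We now fix an adapted lattice $W$ of defect $\le\frac12$, and a number $\delta\le10^{-4}/n$ which is a power of $p$. We may assume that the free lattice $N_0\subset\det M$ of corollary \ref{deg} is $G$-stable. For $m\ge1$ choose an enlargement $W_m$ with
\[
\vp^{\delta/p^m}W^{\natural}\subset W_m\subset W^{\natural}\;.
\]
It has defect $\le\delta/p^m$. The module $W_m/\vp^{1/2}W_m$ is a $\Pi$-stable subquotient of $W_0/\vp W_0$. Let $\varphi^m:\Oh_{1/2}\to\Oh_1$ be the $p^m$-th power map, and put
\[
P_m=\varphi^{m*}(W_m/\vp^{1/2}W_m)\;.
\]
This is a vector bundle over $\Oh_1$ with $\Pi$-action. It is obtained from $W_m/\vp^{1/p^m}$ by transport along the isomorphism $\varphi^m:\Oh_{1/p^m}\to\Oh_1$. The $P_m$ have two properties which are uniform in $m$.

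\begin{itemize}
\item[(P1)] The positive sections of $P_m/\vp^{1/2}$ are killed by $\vp^{\delta}$.
\item[(P2)] There are a finite covering of $\eX$ by charts $U$ and an open subgroup $H\subset\Pi$, independent of $m$, with the following property. Over each $\tU$ there are $H$-invariant sections $v_i$ of $P_m$ and $w_i$ of $P_m^{\vee}$ such that $\sum v_i\otimes w_i$ is a scalar of valuation at most $3\delta$.
\end{itemize}

Indeed (P1) is the bound for the defect, because $\varphi^m$ transports $L^{\alpha}$ to $L^{p^m\alpha}$. For (P2), note that $P_m=\varphi^m(W_{m,U})/\vp$ on $\tU$, where $\varphi$ acts on the coordinates. Apply proposition \ref{unif} to $\varphi^m(\Lambda)$, and multiply the resulting vectors and forms by $\vp^{\delta}$. Shrink $H$ so that $\gamma(\vp^{\delta})/\vp^{\delta}\equiv1\bmod\vp$ for $\gamma\in H$. Lemma \ref{hartogs}, transported by $\varphi^m$, then shows that we get sections of $P_m$ and $P_m^{\vee}$, and that they are invariant.

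\begin{prop}\label{gen}
There are a good model $\Yh$ and an ample line bundle $A$ on it, both independent of $m$, with the following property. Let $H'$ be the subgroup of $\Pi$ fixing the function field of $\Yh$. Then finitely many $H'$-invariant global sections of $P_m^{\vee}\otimes A/\vp^{1/2}$ generate a submodule whose cokernel is killed by $\vp^{10\delta}$.
\end{prop}

\begin{proof}
Take $\Yh$ from corollary \ref{AST} for the group $H$, for $a=1$ and $a'=\frac12$, and for all intersections of two of our charts. We may assume that $H'\subset H$ and that the field of constants $K'$ of $\Yh$ contains $p^{1/2}$ and $p^{\delta}$. Let $\Zh$ be the reduction of $\Yh$ modulo $p^{1/2}$. All the pairings $\langle w_i,v_j\rangle$, also between different charts, are then sections of $\Oh_{\Zh}$.

Consider the $H'$-invariant local sections of $P_m^{\vee}/\vp^{1/2}$ whose pairings with all the $v_j$ lie in $\Oh_{\Zh}$. They form a quasi-coherent sheaf on $\Zh$. Choose a coherent subsheaf $\Vh$ which contains the $w_i$ over their charts. The natural map
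\[
\iota:\Vh\otimes\Oh_{1/2}\longrightarrow P_m^{\vee}/\vp^{1/2}
\]
has locally the inverse $w\mapsto\sum w_i\otimes\langle w,v_i\rangle$, up to the scalar in (P2). So its kernel and cokernel are killed by $\vp^{3\delta}$, and there is a global map $\iota'$ with $\iota'\iota=\vp^{6\delta}$. If $f:\Vh\to L^{-1}$ is a homomorphism on $\Zh$, then $f\iota'$ is a positive section of $P_m/\vp^{1/2}$. By (P1) we get $p^{7\delta}f=0$.

Let $\omega$ be the relative dualizing sheaf of $\Yh$. The ring $\eo_{K'}/p^{1/2}$ is self-injective. So by Serre duality $p^{7\delta}$ kills $H^1(\Zh,\Vh\otimes\omega\otimes L)$. Choose a very ample $A_0$ on $\Yh$ such that $A=\omega\otimes L\otimes A_0$ is ample. Let $y$ be a point of $\Yh$ with values in the integers of a finite extension of $K'$. After a finite flat base change there is a section $\ell$ of $A_0$ which vanishes at $y$ but on no component of the special fibre. The sheaf $(\Vh\otimes A)/\ell$ has finite support, so its global sections map onto $y^*(\Vh\otimes A)$. The obstruction to lifting them to $\Vh\otimes A$ lies in a quotient of the above $H^1$. Hence $H^0(\Zh,\Vh\otimes A)$ generates $y^*(\Vh\otimes A)$ up to $p^{7\delta}$. Applying $\iota$, we get the assertion at all classical points, and therefore everywhere.
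\end{proof}

We replace $X$ by the generic fibre of $\Yh$, so that $H'=\Pi$.

\begin{lemma}\label{det}
There is an open subgroup $H''\subset\Pi$, independent of $m$, such that $\det P_m$ has an $H''$-invariant global section $e_m$ whose cokernel is killed by $\vp^{(2n+1)\delta}$.
\end{lemma}

\begin{proof}
Write $\det W_m=\Ih_{\psi_m}N_0$ for $m\ge0$. The $\psi_m$ converge uniformly to a continuous function $\psi_{\infty}$, and $|\psi_m-\psi_{\infty}|\le n\delta/p^m$ for $m\ge1$. The $n$-fold exterior products of the sections in proposition \ref{gen} are sections of $\det P_m^{\vee}\otimes A^n/\vp^{1/2}$. They define a model function $\chi_m$ with $0\le\chi_m\le10n\delta<\frac12$. By lemma \ref{slope} b),
\[
\Delta_z\chi_m\le\deg_z(\det P_m^{\vee}\otimes A^n)=p^m\Delta_z\psi_m+n\deg_zA\;.
\]
So the slopes of $\psi_m-p^{-m}\chi_m$ are bounded by $p^{-m}n\deg A$. Hence $\psi_{\infty}$ is constant on the points of type $2$. These are dense, so $\psi_{\infty}$ is a constant $c$.

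Let $\Jh_{\psi}\subset\Of$ be the fractional ideal with valuation $\psi$. On each chart we have $\det W_{m,U}=\Jh_{\psi_m-\psi_0}$. This gives a $\Pi$-equivariant identification
\[
\det P_m=\varphi^{m*}(\Jh_{\psi_m-\psi_0}\otimes\det\Eh)\;.
\]
The $\Oh_1$-bundle $\Jh_{-\psi_0}\otimes\det\Eh$ has the same local degrees as $N_0$. By proposition \ref{line} a) it has a global generator $e$. Let $H''\subset H$ be an open subgroup which preserves $\Jh_{-\psi_0}$ and fixes $e$. Choose $c_m\in\delta\Z$ with $n\delta\le c_m-p^mc\le(n+1)\delta$. Then $0\le c_m-p^m\psi_m\le(2n+1)\delta$. So $e_m=\vp^{c_m}\varphi^m(e)$ has the required properties.
\end{proof}

\begin{prop}\label{period}
There are integers $a<b$ and homomorphisms in both directions between $P_a/\vp^{1/5}$ and $P_b/\vp^{1/5}$ whose two compositions are multiplication by $\lambda^4$, where $\lambda=\vp^{(12n+1)\delta}$.
\end{prop}

\begin{proof}
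For sections $s_1,\ldots,s_n$ of $P_m^{\vee}\otimes A/\vp^{1/2}$ put
\[
[s_1,\ldots,s_n]=\langle s_1\wedge\cdots\wedge s_n,e_m\rangle\;.
\]
For the sections of proposition \ref{gen}, these minors are $H''$-invariant sections of $A^n/\vp^{1/2}$, and locally one of them divides $\lambda$. By corollary \ref{AST} their reductions modulo $\vp^{1/4}$ lie in $\Phi=H^0(\Yh',A^n/p^{1/4})$, for a model $\Yh'$ independent of $m$. The set $\Phi$ is finite.

From now on we compute modulo $\vp^{1/4}$. For each $m$ and each value taken by the minors, choose one $n$-tuple with this value. Allowing repetitions, we get a list of $r=n|\Phi|$ sections, one of whose minors divides $\lambda$ at any given point. There are only finitely many possibilities for the family of all minors of such a list. So there are $a<b$ for which the lists $s_1,\ldots,s_r$ of $P_a$ and $s_1',\ldots,s_r'$ of $P_b$ have the same minors.

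Locally choose $I=(i_1,\ldots,i_n)$ and $h$ with $h[s_{i_1},\ldots,s_{i_n}]=\lambda$, and put
\[
u_I(s)=h\sum_{\nu=1}^n[s_{i_1},\ldots,s,\ldots,s_{i_n}]\,s'_{i_{\nu}}\;,
\]
with $s$ in position $\nu$. By Cramer's rule in $P_b^{\vee}\otimes A$ we have $u_I(s_k)=\lambda s_k'$ for all $k$. The span of the $s_k$ contains $\lambda(P_a^{\vee}\otimes A)$. Hence the maps $\lambda u_I$ glue to a map $u$ with $u(s_k)=\lambda^2s_k'$. By symmetry there is a $u'$ with $u'(s_k')=\lambda^2s_k$. Then $u'u-\lambda^4$ and $uu'-\lambda^4$ are killed by $\lambda$, so they vanish modulo $\vp^{1/5}$. Now twist by $A^{-1}$ and dualize.
\end{proof}

The next lemma is a truncated form of the usual correspondence between Frobenius modules and local systems.

\begin{lemma}\label{frob}
Let $P$ be a vector bundle of rank $n$ over $\Oh_s$ on $\tX$, where $s\le1$, and let $f\ge1$. Assume that there are maps $u:P\to\varphi^{f*}P$ and $u':\varphi^{f*}P\to P$ whose compositions equal a scalar $\rho$ with $v(\rho)\le s/10$. Then $P/\vp^{s/2}$ has $n$ global sections whose span contains $\rho P$.
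\end{lemma}

\begin{proof}
Put $Q=p^f$. Let $\mathbb{V}$ be the image in $P/\vp^{s/2}$ of the sheaf of solutions of $\varphi^f(z)=u(z)$. It is a sheaf of $\F_Q$-vector spaces. A stalk of $\Oh_s$ has the form $R/\vp^s$, where $R$ is a $\vp$-adically complete valuation ring of characteristic $p$ with algebraically closed field of fractions. Lift $u$ to a matrix $U$ over $R$. Then $\rho U^{-1}$ is integral.

By Lang's theorem, the solutions of $z^{(Q)}=Uz$ have an $\F_Q$-basis which forms an invertible matrix $Z$ over the field of fractions. This matrix is integral. From $(Z^{-1})^{(Q)}=Z^{-1}U^{-1}$ we see that $\rho Z^{-1}$ is integral too. If $z^{(Q)}=Uz+\vp^sy$, then $h\mapsto U^{-1}(\vp^sy+h^{(Q)})$ is a contraction of $\vp^s\rho^{-1}R^n$, and its fixed point $h$ makes $z+h$ an exact solution. So every stalk of $\mathbb{V}$ has exactly $Q^n$ elements, with the columns of $Z$ as a basis.

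Extend these columns to local sections of $\mathbb{V}$. The relations $ZZ'=Z'Z=\rho$, for a suitable matrix $Z'$, persist on a neighbourhood. So the sections remain $\F_Q$-independent there, and $\mathbb{V}$ is locally constant. By lemma \ref{coh} it is constant, and a basis of it gives the required sections.
\end{proof}

\begin{proofof} {\bf theorem \ref{main}}
Take $a<b$ from proposition \ref{period}, and put $P=\varphi^{a*}(W_b/\vp^{1/2}W_b)$. Then $P_b=\varphi^{(b-a)*}P$. Multiplication by $\vp^{\delta/p^a}$ maps $W_a$ and $W_b$ into each other. This gives maps between $P$ and $P_a$ whose compositions are $\vp^{2\delta}$. So $P/\vp^{1/5}$ satisfies the hypothesis of lemma \ref{frob} with $\rho=\lambda^4\vp^{2\delta}$, since $v(\rho)\le54n\delta\le\frac1{50}$.

Put $s'=p^{-a}/10$. Transporting back along $\varphi^a$, we get $n$ global sections of $W_b/\vp^{s'}$ whose span contains $\vp^{s'/5}W_b$. Let $W'\subset W_b$ be the preimage of this span. It is a lattice, and $\vp^{s'}W_b\subset\vp^{4s'/5}W'$. Hence local lifts of the $n$ sections are bases of $W'$, and they are well defined modulo $\vp^{4s'/5}W'$. By lemma \ref{coh} b), $W'$ is free. So $M$ is free on $\tX$, and lemma \ref{red} concludes the proof.
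\end{proofof}

\section{Connections and their $p$-adic representations}

Assume that $X$ has a good model $\eX$ over $\eo_K$, as is the case after a finite extension of $K$. Let $k$ be the residue field of $K$, and put $A_K=W(\eo_F)\otimes_{W(k)}\eo_K$. A {\it $K$-untilt} is an untilt $\Omega$ of characteristic zero together with an extension of $W(\eo_F)\to\eo_{\Omega}$ to $A_K$. The $K$-untilts correspond to the ideals generated by primitive elements $\xi_{\Omega}$ of degree one \cite{FF}. For $b\in A_K$ we write $\Omega\equiv C\bmod b$ if $(\xi_{\Omega},b)=(\xi_C,b)$. In this case $\Oh^+/b=\Osp/b$ as sheaves of $\eo_K$-algebras. We consider two situations:
\begin{itemize}
\item[(i)] $b=\pi^N$ with $N\ge1$, and $\Omega\equiv C\bmod\pi^{N+1}$.
\item[(ii)] $\eX$ is smooth, $b=[\vp^a]$ with $a>0$, and $\Omega\equiv C\bmod b$.
\end{itemize}
Let $\MIC_b(X_{\Omega})$ be the category of vector bundles with connection on $X_{\Omega}$ whose Taylor isomorphism converges on the tube of all pairs of points which are congruent modulo $b$ in $\eX$.

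\begin{theorem}\label{conn}
Let $\Omega$ be a $K$-untilt away from $\infty$. In both situations there is an exact, fully faithful and rank preserving tensor functor
\[
\rho_{\Omega}:\MIC_b(X_{\Omega})\longrightarrow\Rep_{\pi_1(\oX)}(\Omega)\;.
\]
\end{theorem}

\begin{proof}
Let $S$ be a perfectoid space over $C$, and let $S^{\sharp}$ be the corresponding space over $\Omega$. Call $f:S\to X_C$ and $g:S^{\sharp}\to X_{\Omega}$ {\it congruent} if they induce the same morphism of ringed spaces $(|S|,\Oh^+/b)\to\eX$. We claim that for given $f$, the congruent maps $g$ are parametrized locally on $S$ by a relative closed unit disc, and similarly with the roles of $f$ and $g$ exchanged.

In situation (ii) this follows by lifting an \'etale coordinate. In situation (i) we may assume that $f$ maps to a chart and that $f^*y=zf^*x$ with $z$ integral. Choose $x_0,z_0\in\Osp$ congruent to $f^*x$ and $z$ modulo $\pi^{N+1}$. After multiplying $z_0$ by a unit which is congruent to $1$ modulo $\pi^N$, we have $x_0^2z_0=\pi$. The congruent maps $g$ are then given by $x=x_0+\pi^Nu$ and $y=\pi/x$ with $u\in\Osp$. Indeed $y\equiv x_0z_0\bmod\pi^N$, since $x_0^2$ divides $\pi$. This proves the claim.

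Let $E$ be in $\MIC_b(X_{\Omega})$. Given $f$, choose locally a congruent $g$. The Taylor isomorphisms identify the bundles $g^*E$ for different choices, and they satisfy the cocycle condition. So these bundles glue to an $\Os$-bundle $E^{\sharp}$ on $X_{C,v}$. Let $\rho_{\Omega}(E)$ be the corresponding representation under theorem \ref{main}. This is an exact tensor functor which commutes with duals. It remains to show that every global section $s$ of $E^{\sharp}$ comes from a unique horizontal section of $E$.

We first note that an $\Os$-function on the relative closed disc over $S$ comes from $S$. On the circle $|u|=1$ such a function is an invariant series $\sum c_{\alpha}[u]^{\alpha}$ as in the proof of lemma \ref{disc}, and $q^{\alpha}\ne1$ for $\alpha\ne0$. The disc is the union of the circles $|u|=1$ and $|u-1|=1$, whose intersection maps onto $S$.

Now for any $g:S^{\sharp}\to X_{\Omega}$ choose locally a congruent $f$, and consider $f^*s\in g^*E$. By the preceding remark it does not depend on $f$. So we obtain a section of $E$ on the $v$-site of $X_{\Omega}$. It is analytic by \cite{Sch2} Corollary 6.19, hence algebraic. Two maps $g$ which are congruent modulo $b$ admit the same $f$. So the section is compatible with the Taylor isomorphism, that is, horizontal. It induces $s$, and it is clearly determined by $s$.
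\end{proof}

\begin{cor}
a) For large $N$ the element $\xi_C+\pi^{N+1}$ defines a $K$-untilt $\Omega_N$ away from $\infty$. Every vector bundle with connection $E$ on $X$ gives rise to continuous representations $\rho_{\Omega_N}(E)$ of $\pi_1(\oX)$ for all large $N$. For two such bundles and large $N$,
\[
\Hom_{\nabla}(E,E')\otimes_K\Omega_N=\Hom_{\pi_1(\oX)}(\rho_{\Omega_N}(E),\rho_{\Omega_N}(E'))\;.
\]
After the choice of a connection, this applies to every bundle on $X$ whose indecomposable summands over $\oK$ have degree zero.\\
b) Let $\eX$ be smooth. For every $K$-untilt $\Omega$ away from $\infty$ there is an exact tensor functor from the convergent isocrystals on the special fibre, with coefficients in $K$, to $\Rep_{\pi_1(\oX)}(\Omega)$. It satisfies the same formula for homomorphisms.
\end{cor}

\begin{proof}
a) The $\Omega_N$ are distinct and converge to $C$. The $K$-untilts in which $q$ is a root of unity are the zeros of $\log[\ve]$, and these form a discrete set \cite{FF}. The Taylor series of a connection converges on some tube around the diagonal. So (i) applies for large $N$. The last assertion is the criterion of Weil and Atiyah \cite{At} for the existence of a connection.

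b) For small $a$ we have $(\xi_{\Omega},[\vp^a])=(\pi,[\vp^a])=(\xi_C,[\vp^a])$. A convergent isocrystal is a bundle with connection on $X$ whose Taylor series converges on all closed tubes of radius less than one. So (ii) applies.
\end{proof}

\section{Open questions}

{\bf a} Does theorem \ref{main} hold for smooth projective varieties of any dimension? Our proof is limited to curves. It uses the vanishing of $H^2$ on $\tX$ and the structure of reflexive modules in dimension two.

\medskip\noindent
{\bf b} A vector bundle on the relative Fargues--Fontaine curve of $X_C$ now gives a representation at every closed point different from $\infty$. How does its reduction modulo $\mm$ depend on the point? The finiteness of $k$ enters in propositions \ref{line} and \ref{period}, so our argument says nothing at points with transcendental residue field.

\medskip\noindent
{\bf c} Which representations lie in the essential image of $\rho_{\Omega}$, and which of them come from convergent isocrystals?

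\medskip\noindent
{\bf d} Let $E$ be a bundle with connection whose underlying bundle is unstable. Do the characters of the $\rho_{\Omega_N}(E)$ have a limit as $N\to\infty$, and if so, to which Higgs bundle does it belong?

\end{document}
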